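\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\UW}{\operatorname{UW}}
\newcommand{\FR}{\operatorname{FillRad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Slicing a manifold of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold $M$ of dimension $n\geq 3$
admits a map to a polyhedron of dimension $n-1$ whose fibers are connected
graphs of length at most $C_n Vol(M)^{1/n}$. In fact, the best possible bound
on the lengths of fibers is comparable to the Urysohn width of $M$. This
answers a question of Nabutovsky, Rotman and Sabourau in dimensions
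$n\geq3$. We also prove that for orientable $M$ the Urysohn width lies
between two and four times the filling radius.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n$ and volume
$|M|$. We would like to decompose $M$ into pairwise disjoint short curves.
Call a map from $M$ onto a finite polyhedron of dimension $\leq n-1$ a
\emph{slicing} if it is piecewise linear (PL) with respect to a smooth
triangulation of $M$ and its fibers are connected graphs. A point counts as a
graph. Is there always a slicing with fibers of length $\leq C_n|M|^{1/n}$?

For the 2-sphere, Liokumovich \cite{L} constructed a map to a trivalent tree
with fibers of length $\leq 26\sqrt{|M|}$, and Balacheff \cite{B} lowered the
constant to $7.6$. Liokumovich and Zhou \cite{LZ} found maps to the plane
with short fibers on 3-manifolds of positive Ricci curvature. Without
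assumptions on curvature, hypersurfaces cannot be controlled in this way:
the 3-spheres of Papasoglu and Swenson \cite{PS} have bounded volume and
diameter, but cutting them into two large parts requires arbitrarily large
area.

For curves, two weaker statements are known in all dimensions. The first
concerns diameters. The \emph{Urysohn width} $\UW(M)$ is the infimum of those
$d$ for which $M$ has a continuous map to a finite polyhedron of dimension
$\leq n-1$ with fibers of diameter $\leq d$. Guth \cite{Gu3} proved that
\begin{equation}\label{guth}
\UW(M)\leq C_n|M|^{1/n};
\end{equation}
see also \cite{P,N}. This gives no information about lengths. The second
statement is due to Nabutovsky, Rotman and Sabourau \cite{NRS}. They sweep
out $M$ by graphs of length $\leq C_n|M|^{1/n}$ which are allowed to
overlap: the graphs are fibers in an auxiliary pseudomanifold that maps to
$M$ with degree one. They ask whether this pseudomanifold can be taken to be
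$M$ itself \cite[Section 1.1]{NRS}.

We show that it can, as soon as $n\geq3$.

\begin{theorem}\label{volume}
Every closed Riemannian manifold $M$ of dimension $n\geq3$ has a slicing with
fibers of length $\leq C_n|M|^{1/n}$.
\end{theorem}

Theorem \ref{volume} is a consequence of \eqref{guth} and the following more
precise result.

\begin{theorem}\label{width}
Every closed Riemannian manifold $M$ of dimension $n\geq3$ has a slicing with
fibers of length $\leq C_n\UW(M)$.
\end{theorem}

The diameter of a connected graph does not exceed its length, so this is
optimal for each $M$, up to the value of $C_n$. Every upper bound for the
width now becomes a bound for lengths. One can use the diameter of $M$, or
any $R$ such that all balls of radius $R$ have volume $\leq c_nR^n$
\cite{Gu3}. One can also use the bound for manifolds of scalar curvature
$\geq1$, which is proved in \cite{LM} for $n=3$ and in the recent preprint
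\cite{O} for $n\geq4$.

Composing a slicing with a generic PL map to $\R^{n-1}$, we obtain a map
$M\to\R^{n-1}$ such that every connected component of every fiber has length
$\leq C_n|M|^{1/n}$. We make no claim about the total length of these
fibers, which is the subject of a problem of Guth \cite{Gu1}.

Theorem \ref{width} is false for $n=2$. A slicing of a hyperbolic surface
with fibers of length $\leq L$ yields a pants decomposition with curves of
length $\leq2L$. A random surface of genus $g$ has diameter $O(\log g)$
\cite{Mi}, but each of its pants decompositions contains a curve of length at
least $g^{1/6-o(1)}$ \cite{GPY}. The analogue of Theorem \ref{volume} for
surfaces of arbitrary genus contains Buser's conjecture on short pants
decompositions (see \cite{BP,Ch}), and we do not treat it here.

Our second result compares the width with the filling radius. Let $M$ be
oriented, and embed it isometrically in $L^\infty(M)$ by distance functions.
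The \emph{filling radius} $\FR(M)$ is the infimum of those $R$ for which the
integral fundamental class of $M$ vanishes in the $R$-neighbourhood of $M$.
Gromov \cite[Appendix 1]{G1} showed that $2\FR(M)\leq\UW(M)$. We do not know
of an earlier general inequality in the opposite direction.

\begin{theorem}\label{fillrad}
If $M$ is a closed orientable Riemannian manifold of dimension $n\geq3$, then
$$2\FR(M)\leq\UW(M)\leq4\FR(M).$$
\end{theorem}

Thus for these manifolds the filling radius, the Urysohn width and the length
of an optimal slicing are the same invariant up to constants depending on
$n$. In particular, for them \eqref{guth} already follows from Gromov's
inequality $\FR(M)\leq C_n|M|^{1/n}$.

Gromov asked whether widths are essentially monotone under 1-Lipschitz maps
of non-zero degree \cite[Section 7.3]{G2}. Theorem \ref{fillrad} settles this
for $\UW$ and degree $\pm1$.

\begin{corollary}\label{monotone}
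Let $M$ and $M'$ be closed oriented Riemannian manifolds of dimension
$n\geq3$. If there is a 1-Lipschitz map $M\to M'$ of degree $\pm1$, then
$\UW(M')\leq2\UW(M)$.
\end{corollary}

Here is the idea of the proofs. Take a fine triangulation of $M$ and remove a
tiny ball from each $n$-simplex. What is left retracts onto the
$(n-1)$-skeleton with very short fibers. The retraction does not extend over
the balls, because their boundaries go to non-trivial spheres. We are free to
enlarge the target, and for $n\geq3$ this leaves only the homology classes of
the spheres as an obstruction. These classes can be carried from one ball to
another along thin tubes, and a filling of $M$ tells us where to carry them
so that they all cancel. This is enough for Theorem \ref{fillrad}.

A tube that carries a sphere adds a long strand to the fiber over each point
of that sphere. So for Theorem \ref{width} every point must lie on a bounded
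number of spheres, while a filling usually has vertices of very large degree
and very large coefficients. We remove the first defect by passing to a
product of trivalent trees, and the second by spreading the filling along a
long interval.

The obstruction theory that we use is familiar from the study of inessential
manifolds \cite{Ba} and from Dranishnikov's homological criterion for the
macroscopic dimension of universal covers \cite{D}. Tubes that carry
topological charge are modelled on the dipoles of Brezis, Coron and Lieb
\cite{BCL}. The rounding of a real filling to an integral one is an idea that
we take from \cite{CDMW}.

\section{Moving spheres along galleries}

From now on $n\geq3$. The letter $C$ denotes constants that depend only on
$n$.

For every sufficiently small $\epsilon>0$ there is a smooth triangulation $T$
of $M$ with the following property: if all simplices of $T$ are made regular
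Euclidean simplices with edge $\epsilon$, then the triangulating
homeomorphism is $C$-bilipschitz \cite{BDG,Bo}. How small $\epsilon$ must be
depends on $M$, but $C$ does not. Comparing volumes, we see that each vertex
lies in at most $C$ simplices.

The $n$-simplices of $T$ will be called \emph{chambers}. Two chambers are
\emph{adjacent} if they share an $(n-1)$-face. A \emph{gallery} of length
$|\gamma|=k$ is a sequence $\gamma=(\tau_0,\dots,\tau_k)$ of oriented
chambers in which consecutive chambers are adjacent and induce opposite
orientations on their common face.

Suppose that two chambers contain the endpoints of a geodesic of length $r$.
Then, up to the orientation of the last chamber, they are joined by a gallery
of length $\leq C(1+r/\epsilon)$ that stays within $C\epsilon$ of the
geodesic. Indeed, the geodesic can be divided into at most $C(1+r/\epsilon)$
arcs, each contained in the open star of a vertex, and any two chambers of a
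star are joined by a gallery of length $\leq C$ in that star.

Let $A$ be the free abelian group generated by the chambers, with the
convention that reversing the orientation changes the sign. For a gallery we
set $\partial\gamma=\tau_k-\tau_0\in A$. In the sums over $\tau$ below each
chamber is taken once. Its orientation will not matter, because $\tau$
appears twice in every term.

\begin{proposition}\label{transport}
Let $Y$ be a finite simplicial or cubical complex, and let $j:T\to Y$ be a
finite-to-one cellular PL map. Suppose that finitely many galleries
$\gamma_i$ and oriented $n$-cells $\sigma_i$ of $Y$ satisfy
\begin{equation}\label{balance}
\sum_\tau\tau\otimes j_\#\partial\tau=\sum_i\partial\gamma_i\otimes\partial\sigma_i
\qquad\text{in }A\otimes C_{n-1}(Y).
\end{equation}
Then $M$ has a slicing in which every fiber either lies in two adjacent
chambers and has length $\leq C\epsilon$, or satisfies the following
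conditions for some $y\in Y$.
\begin{enumerate}
\item[(a)] It is contained in the union of the chambers that meet
$j^{-1}(y)$ and of the galleries $\gamma_i$ with $y\in\sigma_i$.
\item[(b)] Its length is at most
$C\epsilon\big(1+\#j^{-1}(y)+\sum_{i:\,y\in\sigma_i}|\gamma_i|\big)$.
\end{enumerate}
\end{proposition}

The cells $\sigma_i$ need not be distinct. The proof uses two lemmas, and
both need the assumption $n\geq3$. The first lemma adds a sphere to a disc
without collapsing anything.

\begin{lemma}\label{band}
Let $D$ be an oriented $(n-1)$-simplex and let $S$ be the oriented boundary
of an $n$-cell. Choose $(n-2)$-simplices $\alpha$ in the interior of $D$ and
$\beta$ in the interior of a facet of $S$. Form a polyhedron $Z$ by gluing the
two ends of the band $\alpha\times[0,1]$ to $\alpha$ and $\beta$. Then there
is a PL map $D\to Z$ which is the identity on $\partial D$, is at most
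two-to-one, and takes the fundamental chain of $D$ to $D+S$.
\end{lemma}

\begin{proof}
Let $\hat\alpha$ be the double of $\alpha$ along its boundary. It is a sphere
of dimension $n-2\geq1$. Slitting $D$ along $\alpha$ has the same effect as
removing an open ball, and the new boundary component is $\hat\alpha$. The
same holds for $S$ slit along $\beta$. Join the two new boundary components
by the cylinder $\hat\alpha\times[0,1]$. The result is a connected sum of $D$
and $S$, so it is PL homeomorphic to $D$ relative to $\partial D$.

Map it to $Z$ by closing the slits and folding the cylinder onto the band.
Every point has at most two preimages. The two sheets of the cylinder cover
the band with opposite orientations, so the image chain is $D\pm S$. We may
exchange the two sheets at the end attached to $S$. This reverses the
orientation of the gluing, so both signs occur.
\end{proof}

The second lemma fills in the balls.

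\begin{lemma}\label{ball}
Let $K$ be the $(n-1)$-skeleton of a simplex $\Delta$ of dimension $\geq n$,
and let $\tau$ be an $n$-simplex. Suppose that $g:\partial\tau\to K$ is a
finite-to-one PL map with $g_*[\partial\tau]=0$ in $H_{n-1}(K;\Z)$. Then $g$
extends to a PL map $\tau\to K$ whose fibers have dimension $\leq1$.
\end{lemma}

\begin{proof}
The complex $K$ is $(n-2)$-connected and $n-1\geq2$. By the Hurewicz theorem
$g$ has a PL extension $\tau\to K$. Triangulate $\tau$ so that this extension
is affine on simplices and each simplex meets $\partial\tau$ in a single face
or not at all. Move the images of the interior vertices to nearby points of
$\Delta$ in general position. We get an extension $\tau\to\Delta$ of $g$ that
is injective on each simplex and has image as close to $K$ as we wish.

We push this map back into $K$ by radial projections, as in the deformation
theorem of Federer and Fleming. Let $k=\dim\Delta,\dots,n$ in turn. Assume
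that $\tau$ is subdivided into convex cells, that the current map sends each
cell injectively and projectively into a $k$-face of $\Delta$, and that its
image is close to $K$.

In every $k$-face choose a point near the barycenter. It is not in the
image. If $k>n$, choose it also outside the affine spans of the images of the
cells that are mapped to this face; these spans have dimension $\leq n<k$.
Now compose with the radial projections from the chosen points. They fix the
$(k-1)$-skeleton, are uniformly Lipschitz near $K$, and are projective on the
cone over each facet. Hence for $k>n$ the new map satisfies, after a
subdivision, the same assumptions with $k-1$ in place of $k$. For $k=n$ the
new map takes values in $K$ and is projective on each cell of a subdivision,
with fibers of dimension $\leq1$.

Finally, triangulate the cells and replace the map on each simplex by the
affine map with the same values at the vertices. The image of the simplex
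does not change, since in both cases it is the convex hull of these values.
So the fibers still have dimension $\leq1$. On $\partial\tau$ the map is
still $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transport}]
We first define a map $g$ on the $(n-1)$-skeleton of $T$ by modifying $j$.

Suppose that the gallery $\gamma_i$ passes from $\tau$ to $\tau'$ through a
face $F$. Orient $F$ as a part of $\partial\tau'$. Choose a small
$(n-1)$-simplex $D$ in the interior of $F$ on which $j$ is affine. We choose
these simplices to be pairwise disjoint, one for every passage of every
gallery. Apply Lemma \ref{band} to $D$ and $S=-\partial\sigma_i$. Attach a
new band to the $(n-1)$-skeleton of $Y$ along $j(\alpha)$ and $\beta$, and
define $g$ on $D$ as the composition of the map $D\to Z$ with the obvious map
from $Z$ to the enlarged skeleton. Outside the simplices $D$ we put $g=j$.

Let $K_0$ be the $(n-1)$-skeleton of $Y$ together with all the bands. The
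passage that we have just described changes
$\sum_\tau\tau\otimes g_*[\partial\tau]$ by
$-(\tau'-\tau)\otimes\partial\sigma_i$. The whole gallery $\gamma_i$
therefore changes it by $-\partial\gamma_i\otimes\partial\sigma_i$. By
\eqref{balance} the final value of the sum is zero. The chambers form a basis
of $A$, so
$$g_*[\partial\tau]=0\quad\text{in }H_{n-1}(K_0;\Z)\quad\text{for every chamber }\tau.$$

Let us record where the preimages under $g$ lie. If $y\in K_0$ belongs to
$Y$, then
\begin{equation}\label{count}
\#g^{-1}(y)\leq2\,\#j^{-1}(y)+2\sum_{i:\,y\in\sigma_i}|\gamma_i|,
\end{equation}
and every chamber that meets $g^{-1}(y)$ is one of those listed in (a). Any
other point of $K_0$ lies in a band and has at most two preimages, both in
the interior of the same $(n-1)$-face.

Triangulate $K_0$ and regard it as a subcomplex of the $(n-1)$-skeleton $K$
of a large simplex. For each chamber, Lemma \ref{ball} gives an extension
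$G_\tau:\tau\to K$ of $g|_{\partial\tau}$. A fiber of $G_\tau$ has at most
one segment in each simplex of a fixed triangulation of $\tau$. So the
lengths of all fibers of all the maps $G_\tau$ have a finite upper bound. We
measure lengths in the metric made of regular simplices.

Let $\tau_s\subset\tau$ be the image of $\tau$ under the homothety of ratio
$s$ about its center. On $\tau_s$ we define $f$ to be the rescaled map
$G_\tau$. We fix $s$ so small that each fiber of $f$ has total length
$\leq\epsilon$ in the union of all the simplices $\tau_s$.

The shell between $\partial\tau$ and $\partial\tau_s$ is combinatorially the
product of $\partial\tau$ with an interval. Triangulate it in the standard
way, without new vertices. Sending each vertex $v_s$ of $\tau_s$ to the
corresponding vertex $v$ of $\tau$ defines a simplicial retraction $\pi$ of
the shell onto $\partial\tau$. The preimage under $\pi$ of a point with
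barycentric coordinates $(t_v)$ is a broken line formed by the vectors
$t_v(v-v_s)$, so it has length $\leq\epsilon$. On the shell we put
$f=g\circ\pi$.

We have constructed a PL map $f:M\to K$ with fibers of dimension $\leq1$.
Each point lies in at most $C$ chambers, so the Riemannian length of
$f^{-1}(y)$ is at most $C\epsilon(1+\#g^{-1}(y))$. Consider a connected
component of $f^{-1}(y)$. If it misses the $(n-1)$-skeleton of $T$, then it
lies in one simplex $\tau_s$ and has length $\leq C\epsilon$. Otherwise every
chamber that it meets contains a point of $g^{-1}(y)$. By \eqref{count} and
the remarks next to it, all components satisfy the conclusion of the
proposition.

It remains to collapse each component of each fiber to a point. For a PL map
the resulting quotient (the Stein factorization, or Reeb space) is a
polyhedron of dimension $\leq\dim K$, and the quotient map is PL. This is the
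required slicing.
\end{proof}

\section{Short fibers}

In this section we prove Theorem \ref{width}. Put $d=2\UW(M)$. This number is
positive by the Lebesgue covering theorem. Our aim is to satisfy
\eqref{balance} with galleries of length $\leq Cd/\epsilon$, in such a way
that each point of $Y$ lies in at most $C$ of the cells $\sigma_i$.

We begin with a filling for which there is no such bound. Map $M$ to a
polyhedron of dimension $\leq n-1$ with fibers of diameter $<d$. The
preimages of the open stars of a fine subdivision form a finite open cover of
$M$ of multiplicity $\leq n$ by sets of diameter $<d$. Choose $\epsilon<d$ so
small that the chambers have diameter $\leq d$ and the closed star of each
vertex $v$ of $T$ lies in some member $O(v)$ of the cover. In each member
that occurs in this way pick a vertex of $T$, and let $\varphi(v)$ be the
vertex picked in $O(v)$. Then $dist(v,\varphi(v))<d$. If $v_0,\dots,v_n$ span
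a chamber, then all the sets $O(v_i)$ contain this chamber. Hence two of the
vertices $\varphi(v_i)$ coincide.

Order the vertices of $T$. For a simplex $\sigma=[v_0,\dots,v_k]$ with
increasing vertices let
$$P\sigma=\sum_{i=0}^k(-1)^i[v_0,\dots,v_i,\varphi(v_i),\dots,\varphi(v_k)],$$
where a term with a repeated vertex is zero. Let $X$ be the abstract
simplicial complex generated by $T$ and by the vertex sets of all these
terms. It has dimension $\leq n+1$, and the vertex set of each simplex has
diameter $\leq3d$ in $M$. The usual identity
$\partial P+P\partial=\varphi_\#-\mathrm{id}$ gives
\begin{equation}\label{prism}
-\partial P\tau=\tau+P\partial\tau\qquad\text{for every chamber }\tau.
\end{equation}

The vertices of $X$ may have very large degree. The next lemma replaces $X$
with a complex of bounded degree. It is important that the map $j$ has
bounded multiplicity on $T$, although not on $X$.

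\begin{lemma}\label{trees}
There are a subcomplex $V$ of a product of $n+2$ finite trees with vertices
of degree $\leq3$ and a finite-to-one cellular PL map $j:X\to V$ with the
following properties.
\begin{enumerate}
\item[(i)] Each point of $V$ has at most $C$ preimages in $T$.
\item[(ii)] Each cube of $V$ carries a non-empty set of \emph{labels}. They
are simplices of $X$, and of any two of them one contains the other.
\item[(iii)] The labels of a cube are also labels of each of its faces.
\item[(iv)] If a cube lies in $j(\sigma)$, where $\sigma$ is a simplex of
$X$, then its labels are faces of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0,\dots,n+1$ construct a tree $\Gamma_k$ in the shape of a comb. Take
a path that starts at a root, and for each $k$-simplex $a$ of $X$ attach one
extra edge to it, at distinct vertices for distinct $a$. The free end of this
edge is the \emph{tip} of $a$. Let $\lambda_a:[0,1]\to\Gamma_k$ be a PL
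parametrization of the arc from the root to the tip of $a$. This arc contains
no other tip.

A simplex of the barycentric subdivision $X'$ is a chain
$a_0\subset\dots\subset a_l$ of simplices of $X$ of distinct dimensions.
Identify it with the set $\{u\in[0,1]^{l+1}:\max u_i=1\}$ by the PL
homeomorphism that sends the barycenter of each face to the indicator vector
of that face and is affine on the barycentric subdivision. Define
$j(u)\in\Gamma_0\times\dots\times\Gamma_{n+1}$ to have coordinate
$\lambda_{a_i}(u_i)$ in the tree with index $\dim a_i$, and the root as each
of its other coordinates. These definitions agree on common faces. The map
$j$ is injective on every simplex of $X'$ and takes it onto a union of cubes
of the same dimension. Let $V=j(X)$.

We call $a$ a label of a cube if one of the coordinates is identically equal
to the tip of $a$ on this cube. Property (iii) is clear, and labels exist
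because $\max u_i=1$. If some coordinate of $j(x)$ is the tip of $a$, then
$a$ is a vertex of the smallest simplex of $X'$ containing $x$. This gives
(ii) and (iv). It also gives (i), since a given vertex $a$ belongs to at most
$C$ simplices of the barycentric subdivision of $T$.
\end{proof}

We now introduce coefficients that keep track of orientations. If $M$ is
orientable, all the groups below are equal to $\Z$.

Let $U$ be a set of chambers that is connected under adjacency. Denote by
$\Lambda(U)$ the subgroup of $A$ generated by the chambers of $U$, modulo the
boundaries of galleries contained in $U$. Any oriented chamber of $U$
generates $\Lambda(U)$. This group is $\Z/2$ if some gallery in $U$ joins a
chamber to the same chamber with the opposite orientation, and is $\Z$
otherwise. The \emph{norm} of an element is its absolute value in the second
case, and is $0$ or $1$ in the first.

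\begin{lemma}\label{pairing}
Suppose that any two chambers of $U$ can be joined in $U$ by at most $r$
steps between adjacent chambers. If a sum of $k$ oriented chambers of $U$
vanishes in $\Lambda(U)$, then in $A$ it equals the sum of the boundaries of
$k/2$ galleries of length $\leq3r+1$.
\end{lemma}

\begin{proof}
If $\Lambda(U)=\Z$, then half of the terms represent $1$ and half represent
$-1$. Match them in pairs $\tau,-\tau'$, where $\tau$ and $\tau'$ represent
$1$. A shortest gallery from $\tau'$ to the chamber underlying $\tau$
arrives with the orientation of $\tau$.

If $\Lambda(U)=\Z/2$, then $k$ is even. Fix a chamber and a tree of shortest
paths from it in the adjacency graph of $U$. One of the fundamental cycles of
this tree reverses the orientation, and it has length $\leq2r+1$. Hence any
two oriented chambers of $U$ are joined by a gallery of length $\leq3r+1$,
and the terms can be paired arbitrarily.
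\end{proof}

For each simplex $a$ of $X$ choose one of its vertices. Choose a ball $B(a)$
of radius $R=Cd/\epsilon$ in the adjacency graph of chambers that contains
every chamber within Riemannian distance $3d$ of this vertex. For a cube $q$
of $V$ let $U(q)$ be the union of the balls $B(a)$ over the labels $a$ of
$q$. By (ii) any two of these balls intersect. So any two chambers of $U(q)$
are joined in $U(q)$ by at most $4R$ steps. By (iii) we have
$U(q)\subset U(q')$ whenever $q'$ is a face of $q$.

A \emph{twisted chain} is a sum $\sum c(q)\,q$ over the cubes of a given
dimension, with $c(q)\in\Lambda(U(q))$. The inclusions $U(q)\subset U(q')$
define the boundary of a twisted chain, and $\partial\partial=0$. Put
$$z=\sum_\tau\tau\otimes j_\#\tau,\qquad c=-\sum_\tau\tau\otimes j_\#P\tau.$$
By (iv), a cube $q$ that occurs in $j_\#\tau$ or in $j_\#P\tau$ has
$\tau\in U(q)$. So $z$ and $c$ define twisted chains. By (i), each
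coefficient of $z$ is a sum of at most $C$ oriented chambers.

We claim that $\partial c=z$ as twisted chains. Indeed, by \eqref{prism},
$$\partial c-z=\sum_\tau\tau\otimes j_\#P\partial\tau
=\sum_F(\tau_F-\tau_F')\otimes j_\#PF.$$
Here $F$ runs over the oriented $(n-1)$-faces of $T$, each face taken once,
and the two chambers containing $F$ are oriented so that $F$ occurs with the
sign $+$ in $\partial\tau_F$ and with the sign $-$ in $\partial\tau'_F$. If
$q$ occurs in $j_\#PF$, then both chambers belong to $U(q)$ by (iv). They
form a gallery, so $\tau_F-\tau'_F=0$ in $\Lambda(U(q))$. This proves the
claim.

The coefficients of $c$ may be very large. Let $m\geq1$ be an integer that
bounds their norms, and let $Y=[0,m]\times V$, where the interval is
subdivided at the integers. This is a subcomplex of a product of $n+3$ trees
with vertices of degree $\leq3$. Therefore each point of $Y$ lies in at most
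$4^{n+3}$ cubes, whatever the value of $m$. To a cube of $Y$ we assign the
set $U$ of its projection to $V$. We identify $V$ with $\{0\}\times V$.

\begin{lemma}\label{rounding}
There is a twisted chain $c'$ in $Y$ with $\partial c'=z$, all of whose
coefficients have norm $\leq C$.
\end{lemma}

\begin{proof}
For each $(n+1)$-cube $q$ of $V$ write $c(q)=k(q)\tau_q$, where $\tau_q$ is
an oriented chamber in $U(q)$ and $k(q)$ is an integer with $|k(q)|\leq m$.
For $t=0,\dots,m$ define a twisted chain $c_t$ by
$$c_t(q)=\big\lfloor(1-t/m)\,k(q)\big\rfloor\,\tau_q.$$
Then $c_0=c$, $c_m=0$, and the coefficients of $c_t-c_{t+1}$ have norm
$\leq1$.

The coefficients of $\partial c_t$ have norm $\leq C$. This is obvious at an
$n$-cube $q'$ with $\Lambda(U(q'))=\Z/2$. If $\Lambda(U(q'))=\Z$, then
$\tau_q$ represents $\pm1$ in this group for each $(n+1)$-cube $q\supset q'$.
Since $\partial c=z$, the coefficient of $\partial c_t$ at $q'$ differs from
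$(1-t/m)z(q')$ by at most the number of such cubes $q$.

Now put
$$c'=\sum_{t=0}^{m-1}\Big(\{t\}\times(c_t-c_{t+1})-[t,t+1]\times\partial c_{t+1}\Big).$$
Different terms involve different cubes, so the coefficients of $c'$ have
norm $\leq C$. The boundary telescopes:
$$\partial c'=\sum_{t=0}^{m-1}\Big(\{t\}\times\partial c_t-\{t+1\}\times\partial c_{t+1}\Big)
=\{0\}\times z.\qedhere$$
\end{proof}

We can now finish the proof of Theorem \ref{width}. Represent each
coefficient $c'(q)$ by a sum of at most $C$ oriented chambers of $U(q)$. This
lifts $c'$ to an element $\tilde c\in A\otimes C_{n+1}(Y)$. At an $n$-cube
$q$, the coefficient of
$\sum_\tau\tau\otimes j_\#\tau-\partial\tilde c$ is a sum of at most $C$
oriented chambers of $U(q)$, and it vanishes in $\Lambda(U(q))$. By Lemma
\ref{pairing} it is the sum of the boundaries of at most $C$ galleries of
length $\leq12R+1$. Thus
$$\sum_\tau\tau\otimes j_\#\tau-\partial\tilde c=\sum_i\partial\gamma_i\otimes\sigma_i
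\qquad\text{in }A\otimes C_n(Y),$$
where $|\gamma_i|\leq Cd/\epsilon$ and each $n$-cube occurs at most $C$ times
among the $\sigma_i$. Applying the boundary operator of $Y$ to this equation
gives \eqref{balance} for the map $j|_T$.

Each point $y\in Y$ has at most $C$ preimages in $T$ and lies in $\sigma_i$
for at most $C$ indices $i$. By Proposition \ref{transport} there is a
slicing of $M$ with fibers of length at most
$C\epsilon(1+d/\epsilon)\leq C\UW(M)$. This proves Theorem \ref{width}, and
with \eqref{guth} also Theorem \ref{volume}.

\section{Filling radius}

In this section $M$ is oriented, and all chambers are given the orientation
of $M$. We regard $M$ as a subset of $L^\infty(M)$.

\begin{proof}[Proof of Theorem \ref{fillrad}]
The first inequality is Gromov's. To prove the second, fix $R>\FR(M)$ and
$\eta>0$. Choose $\epsilon$ so small that the chambers have diameter
$\leq\eta$ and the galleries that follow geodesics, as described in Section
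2, stay within $\eta$ of these geodesics.

The fundamental cycle of $T$ bounds a singular chain in the $R$-neighbourhood
of $M$. Glue the simplices of this chain to each other and to $T$ along
equal faces, and subdivide barycentrically sufficiently many times. We
obtain a finite simplicial complex $Y$ containing a subdivision of $T$, an
integral $(n+1)$-chain $c$ in $Y$ with $\partial c=[M]$, and a continuous map
$h$ from $Y$ to the $R$-neighbourhood of $M$. The map $h$ is the identity on
$M$, and the image of every simplex has diameter $\leq\eta$. Let $j:T\to Y$
be the inclusion.

For each simplex $\sigma$ of $Y$ of dimension $n$ or $n+1$, choose a point
$p(\sigma)\in M$ within distance $R$ of $h(\sigma)$ and a chamber
$\ell(\sigma)$ containing $p(\sigma)$. If $\sigma$ is an $n$-simplex of the
subdivision of $T$, we take $p(\sigma)\in\sigma$ and let $\ell(\sigma)$ be
the chamber that contains $\sigma$.

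Let $\omega$ be an $(n+1)$-simplex and let $\sigma$ be one of its $n$-faces,
with incidence number $[\omega:\sigma]=\pm1$. Join $\ell(\omega)$ to
$\ell(\sigma)$ by a gallery $\gamma$ that follows a minimizing geodesic from
$p(\omega)$ to $p(\sigma)$. Take $|c(\omega)|$ copies of the pair
$(\gamma,\pm\sigma)$, where the sign is that of $c(\omega)[\omega:\sigma]$.
Do this for all $\omega$ and $\sigma$, and denote the resulting pairs by
$(\gamma_i,\sigma_i)$. Then
\begin{align*}
\sum_i\partial\gamma_i\otimes\partial\sigma_i
&=\sum_{\omega,\sigma}c(\omega)[\omega:\sigma]\,
\big(\ell(\sigma)-\ell(\omega)\big)\otimes\partial\sigma\\
&=\sum_\sigma(\partial c)(\sigma)\,\ell(\sigma)\otimes\partial\sigma
-\sum_\omega c(\omega)\,\ell(\omega)\otimes\partial\partial\omega
=\sum_\tau\tau\otimes j_\#\partial\tau.
\end{align*}
So Proposition \ref{transport} applies, and it remains to estimate the
diameters of the fibers of the slicing that it provides.

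A fiber contained in two adjacent chambers has diameter $\leq2\eta$. Consider
a fiber that satisfies (a) for a point $y\in Y$. If
$y\in\sigma\subset\omega$, then both $p(\sigma)$ and $p(\omega)$ are within
$R+\eta$ of $h(y)$. A minimizing geodesic between them has length
$\leq2R+2\eta$, so each of its points is within $R+\eta$ of one of the
endpoints. Therefore all galleries $\gamma_i$ with $y\in\sigma_i$ lie in the
ball of radius $2R+3\eta$ about $h(y)$ in $L^\infty(M)$. So do the chambers
that meet $j^{-1}(y)$. Hence the fiber has diameter $\leq4R+6\eta$. Letting
$\eta\to0$ and $R\to\FR(M)$ we get $\UW(M)\leq4\FR(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{monotone}]
A 1-Lipschitz map $M\to M'$ extends to a 1-Lipschitz map
$L^\infty(M)\to L^\infty(M')$. The extension takes the $R$-neighbourhood of
$M$ into the $R$-neighbourhood of $M'$, and it takes $[M]$ to $\pm[M']$.
Hence $\FR(M')\leq\FR(M)$. By Theorem \ref{fillrad},
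$$\UW(M')\leq4\FR(M')\leq4\FR(M)\leq2\UW(M).\qedhere$$
\end{proof}

\end{document}
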